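\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\HC{\mathcal{H}}
\newcommand\CQ{\mathcal{Q}}
\newcommand\CG{\mathcal{G}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fo{\mathfrak{o}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

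\title[Systole growth beyond the $4/3$-bound]{Growth of systole beyond the $4/3$-bound for Riemann surfaces of every large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Principal congruence covers of an arithmetic surface have systole $\frac43\log g+O(1)$, and the constant $\frac43$ has been conjectured to be the largest possible for hyperbolic surfaces. We show that it is not. Every sufficiently large genus~$g$ carries a closed hyperbolic surface of systole at least $(\frac43+\frac1{2000})\log g$, and a sequence of arithmetic surfaces attains $\frac43+\frac3{1000}$. The corresponding constant $\frac23$ for hyperbolic $3$-manifolds is exceeded as well. The proofs rest on a trace estimate for congruence subgroups in which a sign is left free at each of many primes, applied along a class field tower. We also find Hurwitz surfaces of systole at least $\frac43\log g+c\log g/\log\log g$.
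\end{abstract}

\maketitle
\tableofcontents

\section{Signed congruence subgroups and Riemann surfaces}

The closed hyperbolic surfaces with the longest known systole, relative to their genus, come from orders in quaternion algebras. We begin by recalling what they achieve. Manifolds are assumed connected and orientable throughout.

\begin{defn}
The \emph{systole} $\sys(X)$ of a closed hyperbolic manifold~$X$ is the length of its shortest closed geodesic.
\end{defn}

An area comparison gives $\sys(X)\le 2\log(4g-2)$ for a surface of genus~$g$. In the other direction, P.~Buser and P.~Sarnak \cite{BS} (see also R.~Brooks \cite{Br}) proved that
\begin{equation}\label{old}
\sys(X)\ge \tfrac43\log g(X)-c
\end{equation}
along the principal congruence covers attached to a quaternion algebra over~$\Q$. M.~Katz, M.~Schaps and U.~Vishne \cite{KSV} extended \eqref{old} to the principal congruence covers of every compact arithmetic surface. S.~Makisumi \cite{Ma} showed that $\frac43$ cannot be improved for such covers. A conjecture of P.~Schmutz Schaller \cite{Sc}, in the form recorded in \cite[Conjecture~1]{BM}, asserts that $\sys(X)\le\frac43\log g(X)+O(1)$ for all closed hyperbolic surfaces.

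Less has been known when the genus is prescribed. Surfaces of systole $(C-o(1))\log g$ in every large genus were obtained with $C=\frac{19}{120}$ by M.~Katz and S.~Sabourau \cite{KS2}, with $C=\frac29$ by M.~Liu and B.~Petri \cite{LP}, and most recently with $C=1$ by Y.~Cai \cite{Ca}. Our main result improves both on these bounds and on \eqref{old}, and disproves the conjecture.

\begin{thm}\label{main}
For every sufficiently large integer $g$, there is a closed hyperbolic surface $X$ of genus $g$ with
\[
\sys(X)\ge\Big(\frac43+\frac1{2000}\Big)\log g .
\]
\end{thm}

These surfaces are assembled from arithmetic ones, for which we have a better constant.

\begin{thm}\label{arith}
There are closed arithmetic hyperbolic surfaces $X$ of arbitrarily large genus, uniformized by congruence subgroups, with
\[
\sys(X)\ge\Big(\frac43+\frac3{1000}\Big)\log g(X).
\]
\end{thm}

Let $\mathrm{SR}(g)$ be the supremum of $\sys^2/\area$ over all Riemannian metrics in genus~$g$, the systole being the least length of a noncontractible loop. The upper limit of $g\,\mathrm{SR}(g)/(\log g)^2$ lies in $[\frac4{9\pi},\frac1\pi]$ by \cite{BS,KS1}, and its value is asked for in \cite{KSV}. Theorem~\ref{main} and the Gauss--Bonnet formula exclude the left endpoint, even for the lower limit.

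\begin{cor}
We have $\displaystyle\liminf_{g\to\infty}\frac{g\,\mathrm{SR}(g)}{(\log g)^2}>\frac4{9\pi}$.
\end{cor}

\begin{rem}
The recent preprint \cite{BM} states that $\sys(X)\le\frac43\log\area(X)$ in large genus, which conflicts with our results. That statement is deduced from \cite[Proposition~3.3]{BM}, which cannot be correct: applied with $f(x)=\frac9{10}\log x$, it would bound the systole of the Buser--Sarnak surfaces by $\frac{11}{10}\log g+O(1)$, contrary to \eqref{old}. Its proof uses an eigenvalue bound $\lambda_j\le\frac14+Cj/\area(X)$, and this fails for surfaces of large systole. Indeed, as the systole grows, the number of eigenvalues below $\frac14+x$ per unit area tends to a Plancherel mass of size $O(x^{3/2})$.
\end{rem}

In dimension three, principal congruence covers satisfy $\sys(X)\ge\frac23\log\vol(X)-c$ by \cite{KSV}. See \cite{Mu} for the sharpness of this constant and for higher dimensions. G.~Lakeland and C.~Leininger \cite{LL} asked whether the systole of hyperbolic $3$-manifolds can grow faster. For closed manifolds it can.

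\begin{thm}\label{klein}
There are closed arithmetic hyperbolic $3$-manifolds $X$ of arbitrarily large volume with
\[
\sys(X)\ge\Big(\frac23+\frac1{2000}\Big)\log\vol(X).
\]
\end{thm}

The trace fields in these theorems have unbounded degree. Within a single commensurability class we still obtain an unbounded improvement of \eqref{old}. This includes the Hurwitz surfaces, that is, those with $84(g-1)$ automorphisms, for which \cite{KSV} gives \eqref{old} with $c=0$.

\begin{thm}\label{hurwitz}
Let $\Gamma\subset\SL_2(\R)$ be a cocompact lattice consisting of the norm one elements of a quaternion order over the integers of a totally real field. There are $c>0$ and torsion free normal congruence subgroups of\/~$\Gamma$, of arbitrarily large index, whose quotient surfaces satisfy
\[
\sys(X)\ge\frac43\log g(X)+c\,\frac{\log g(X)}{\log\log g(X)} .
\]
In particular, infinitely many Hurwitz surfaces satisfy such a bound.
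\end{thm}

The numerical constants above have not been optimized. We do not determine the optimal constant for surfaces, and the upper bound~$2$ remains far away.

Let us describe the method. If the congruence $\gamma\equiv1$ is relaxed to $\gamma\equiv\pm1$, with independent signs at $\omega$ primes, the covolume is divided by~$2^\omega$. The price is that $2-\tr\gamma$ need no longer be divisible by these primes, so the norm argument of \cite{KSV} is lost. We take the trace field to be a quadratic extension $K/k$, and apply the norm argument to the image of $2-\tr\gamma$ under a $k$-linear form $K\to k$. The form takes integral values whatever the signs are, and positivity at the definite places keeps it from vanishing. It remains to make $\omega$ proportional to the logarithm of the covolume, which we do by letting $k$ run through a class field tower.

The idea of letting a factor $2$ at each of many primes outweigh the discriminant in such a tower is borrowed from the disproof of the unit distance conjecture \cite{OAI}, and the use of primes of degree two follows W.~Sawin \cite{Sa}. The towers are obtained by the method of F.~Hajir, C.~Maire and R.~Ramakrishna \cite{HMR}. Class field towers were applied to arithmetic lattices earlier in \cite{BL}. For other ways of changing the genus by cutting and pasting, see \cite{BS,AM}.

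Section~\ref{sec:est} defines the groups and states the trace estimate, which is proved in Section~\ref{sec:pf}. Covolumes are bounded in Section~\ref{sec:vol}. The fields are constructed in Section~\ref{sec:fields}, and Section~\ref{sec:cone} explains how to adjust the genus. Theorems~\ref{main}, \ref{arith} and~\ref{klein} are proved in Section~\ref{sec:main}, and Theorem~\ref{hurwitz} in Section~\ref{sec:hur}.

\section{Relative trace estimate}\label{sec:est}

Let $k$ be a totally real field of degree $n\ge3$, with ring of integers $O_k$, discriminant $\Delta_k$ and embeddings $v_1,\dots,v_n\colon k\to\R$. Write $\Nm$ for the absolute value of the norm from $k$ to $\Q$. Let $N$ be an odd positive integer, and let $\omega$ be the number of primes of $k$ dividing~$N$. We consider $a,b,\beta\in O_k$ such that
\begin{equation}\label{tau}
\tau=b^2-\beta a^2\equiv0\pmod{N^3},
\end{equation}
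subject to one of the following two sets of conditions.
\begin{itemize}
\item[(F)] \emph{Fuchsian case.} Here $a=1$ and $\beta=-1$. We require $v_1(b)\ge1$ and $|v_i(b)|\le1$ for $i\ge2$, and that $\tau=b^2+1$ be a nonsquare modulo every prime above~$7$.
\item[(K)] \emph{Kleinian case.} Here $b=1$, $\beta^2\in\{2,3,6\}$ and $v_1(\beta)>0$. We require $v_1(a)\ge12^n$ and $\frac14\le v_i(a)\le\frac12$ for $i\ge2$.
\end{itemize}
In both cases $a$ is prime to $N$, the element $\tau$ is not a square, and $\frac14\le v_i(\tau)\le2$ for $i\ge2$. Put
\[
K=k(\sqrt\tau),\qquad \eta=b+\sqrt\tau,\qquad R=O_k+O_k\eta=O_k[\sqrt\tau],
\]
and denote conjugation in $K/k$ by $s\mapsto s'$. Then
\begin{equation}\label{eta}
\eta^2=2b\eta-\beta a^2,\qquad \eta\eta'=\beta a^2 .
\end{equation}

In case (F), the field $K$ is totally real. Let $\sigma_1$ be the embedding above $v_1$ which sends $\eta$ to
\[
\eps=v_1(b)+\sqrt{v_1(b)^2+1}.
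\]
Fix a prime $\fq$ of $k$ above $7$; it is inert in $K$. Let $D$ be the quaternion algebra over $K$ ramified exactly at $\fq O_K$ and at the $2n-1$ real places other than~$\sigma_1$.

In case (K), the field $K$ has a single complex place $\sigma_1$, which lies above~$v_1$. Let $D$ be ramified exactly at the $2n-2$ real places. All references to $\fq$ are to be ignored in this case.

Let $\CQ$ be a maximal order of the division algebra $D$, and let $\tr$ denote the reduced trace. Through $\sigma_1$, the group $\CQ^1$ of norm one elements is a cocompact lattice in $\SL_2(\R)$ or $\SL_2(\C)$, see \cite[Chapter~8]{MR}. For a prime $\fp$ of $k$, let $\fo_\fp$ be the completion of $O_k$, and set $O_\fp=O_K\otimes_{O_k}\fo_\fp$. For $\fp\ne\fq$ we fix an identification $\CQ\otimes_{O_k}\fo_\fp=\Mat_2(O_\fp)$.

Given a positive integer $w$ prime to $7N$, define lattices in $O_\fp$ by
\[
J_\fp=\begin{cases}
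\fo_\fp N+\fo_\fp\,\sqrt\tau/N&\text{if }\fp\mid N,\\
w(\fo_\fp a+\fo_\fp\eta)&\text{if }\fp\nmid N,
\end{cases}
\]
and let
\[
H_\fp=\{\gamma\in\SL_2(O_\fp):\ \gamma-1\in\Mat_2(J_\fp)\}.
\]
Lemma~\ref{square} below shows that $J_\fp$ is closed under multiplication. Since the inverse of $\gamma$ is its adjugate, $H_\fp$ is an open subgroup of $\SL_2(O_\fp)$. It is the whole group for almost all~$\fp$.

\begin{defn}
The \emph{signed congruence subgroup} $\Gamma_w$ consists of those $\gamma\in\CQ^1$ which lie in $\pm H_\fp$ for every $\fp\mid N$, and in $H_\fp$ for every other $\fp\neq\fq$. The sign may depend on~$\fp$. We let $X_w$ be the quotient by $\Gamma_w$ of the hyperbolic plane $\HC^2$ in case~(F), and of hyperbolic space $\HC^3$ in case~(K).
\end{defn}

\begin{thm}\label{trace}
Let $1\ne\gamma\in\Gamma_w$. In case {\rm(F)}, if $j\in\{0,1\}$ and $w^n\ge5^n\eps^j$, then
\[
|\sigma_1(2-\tr\gamma)|\ge21\,\eps^{4j+2}.
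\]
In case {\rm(K)}, we have
\[
|\sigma_1(2-\tr\gamma)|\ge90\,v_1(a)^2/128^n .
\]
\end{thm}

Both lower bounds are at least $21$, so $\gamma$ is hyperbolic or loxodromic. Its translation length $\ell$ satisfies $e^{\ell/2}\ge|\sigma_1(\tr\gamma)|-1\ge|\sigma_1(2-\tr\gamma)|-3$. This gives the following.

\begin{cor}\label{syscor}
Under the hypotheses of Theorem~\ref{trace}, the group $\Gamma_w$ acts freely, and the closed manifold $X_w$ satisfies
\[
\sys(X_w)\ge\begin{cases}(8j+4)\log\eps&\text{in case {\rm(F)}},\\
4\log v_1(a)-10n&\text{in case {\rm(K)}}.\end{cases}
\]
\end{cor}

\section{Proof of relative trace estimate}\label{sec:pf}

We first locate the traces. Consider the $O_k$-lattice
\[
M=w^2(O_ka^2+O_k\eta)\subset K,
\]
with completions $M_\fp$. If $\fp\mid N$ or $\fp=\fq$, then $w$ and $a$ are units at~$\fp$, so that $M_\fp=\fo_\fp+\fo_\fp\sqrt\tau$.

\begin{lemma}\label{square}
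The product of two elements of $J_\fp$ lies in $J_\fp\cap M_\fp$.
\end{lemma}

\begin{proof}
For $\fp\nmid N$, the products of the generators are $w^2a^2$, $w^2a\eta$ and $w^2\eta^2$. By \eqref{eta} they lie in $M_\fp$, which is contained in $J_\fp$. For $\fp\mid N$, the products are $N^2$, $\sqrt\tau$ and $\tau/N^2$. By \eqref{tau} they lie in $\fo_\fp N+\fo_\fp\sqrt\tau\subset J_\fp\cap M_\fp$.
\end{proof}

\begin{lemma}\label{inM}
If $\gamma\in\Gamma_w$, then $2-\tr\gamma\in M$.
\end{lemma}

\begin{proof}
We check this at each prime. For $h\in H_\fp$, we have $2-\tr h=\det(h-1)\in M_\fp$ by Lemma~\ref{square}. If $\fp\mid N$, then $4\in M_\fp$, and so also
\[
2-\tr(-h)=4-(2-\tr h)\in M_\fp .
\]
Finally, $2\tau$ is a unit at $\fq$, so $M_\fq=O_\fq$ and there is nothing to check at~$\fq$.
\end{proof}

Let $\lambda\colon K\to k$ be the $k$-linear form with $\lambda(1)=1$ and $\lambda(\eta)=0$. Explicitly,
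\begin{equation}\label{lambda}
\lambda(s)=\frac{\eta s'-\eta's}{\eta-\eta'},\qquad\text{and}\qquad\lambda(M)=w^2a^2O_k .
\end{equation}
Suppose that $v_i(\beta)<0$. By \eqref{eta}, the two values of $\eta$ above $v_i$ have opposite signs. Hence \emph{$v_i(\lambda(s))$ is a convex combination of the two values of $s$ above~$v_i$}.

\begin{proof}[Proof of Theorem~\ref{trace}]
Put $s=2-\tr\gamma\in M$. This is the reduced norm of $\gamma-1\ne0$. As $D$ is definite at every real place $\sigma\neq\sigma_1$, we have, as in \cite[Proposition~3.1]{KSV},
\begin{equation}\label{pos}
0<\sigma(s)\le4\qquad(\sigma\ne\sigma_1).
\end{equation}

In case (F), $M=w^2R$ and $\eta$ is a unit of $R$. Therefore $x=\lambda(\eta^{-2j}s)$ lies in $w^2O_k$. For $i\ge2$, the values of $\eta^{-2j}$ above $v_i$ are positive and at most $(1+\sqrt2)^2<6$. By \eqref{pos} and convexity, $0<v_i(x)<24$. In particular $x\ne0$, so $\Nm(x)\ge w^{2n}$ and
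\[
|v_1(x)|\ge w^{2n}/24^{n-1}\ge25\,\eps^{2j}.
\]
On the other hand, $\sigma_1(\eta')=-\eps^{-1}$, and $0<\sigma_1(s')\le4$ by \eqref{pos}. Thus \eqref{lambda} gives
\[
|v_1(x)|=\frac{|\eps^{2j+1}\sigma_1(s')+\eps^{-2j-1}\sigma_1(s)|}{\eps+\eps^{-1}}
\le4\eps^{2j}+\eps^{-2j-2}|\sigma_1(s)| .
\]
Comparing the two inequalities proves the first assertion.

In case (K), put $x=\lambda(s)\in a^2O_k$. Some embedding $v_i$ with $i\ge2$ makes $\beta$ negative, and there $v_i(x)>0$ by convexity. Hence $x\neq0$, and
\[
\Nm(x)\ge\Nm(a)^2\ge v_1(a)^2/16^{n-1}.
\]
For every $i\ge2$, the values of $\eta$ above $v_i$ are $1\pm\sqrt{v_i(\tau)}$, so \eqref{lambda} and \eqref{pos} give $|v_i(x)|\le4\max(1,v_i(\tau)^{-1/2})\le8$. It follows that $|v_1(x)|\ge v_1(a)^2/128^{n-1}$. At $\sigma_1$, the conjugation of $K/k$ is complex conjugation, and $v_1(\tau)\le-1$. Therefore
\[
|v_1(x)|\le|\sigma_1(s)|\sqrt{\frac{1+|v_1(\tau)|}{|v_1(\tau)|}}\le\sqrt2\,|\sigma_1(s)| .
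\]
Since $128/\sqrt2>90$, the second assertion follows.
\end{proof}

\section{Covolume of signed congruence subgroups}\label{sec:vol}

We will use the standard formula
\begin{equation}\label{count}
|\SL_2(B)|=|B|^3\prod_{\mathfrak m}\big(1-|B/\mathfrak m|^{-2}\big)
\end{equation}
for a finite commutative ring $B$, where $\mathfrak m$ runs over its maximal ideals.

\begin{lemma}\label{local}
Let $q$ be the norm of $\fp$. Then
\[
[\SL_2(O_\fp):H_\fp]\le(1-q^{-2})^{-2}\,[O_\fp:J_\fp]^3 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{square}, $E=\fo_\fp+J_\fp$ is a ring in which $J_\fp$ is an ideal. Choose $e\ge1$ with $\fp^eO_\fp\subset J_\fp$, and let a bar denote the image in $O_\fp/\fp^eO_\fp$. Then $H_\fp$ is the preimage in $\SL_2(O_\fp)$ of the kernel of $\SL_2(\bar E)\to\SL_2(E/J_\fp)$. As $E$ has rank two over $\fo_\fp$, it has at most two maximal ideals, each of index at least~$q$. By \eqref{count}, the kernel has order at least
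\[
(1-q^{-2})^2\,|\bar E|^3/|E/J_\fp|^3=(1-q^{-2})^2\,|\bar J_\fp|^3,
\]
whereas $|\SL_2(\bar O_\fp)|\le|\bar O_\fp|^3$.
\end{proof}

\begin{prop}\label{volume}
In both cases,
\[
\vol(X_w)\le2^{-\omega}\Big(2^n\Delta_k\Nm(\tau)^{1/2}\Nm(a)\,w^{2n}\Big)^3 .
\]
\end{prop}

\begin{proof}
Relative to the basis $1,\sqrt\tau$ of $R$, the given basis of $J_\fp$ has determinant $1$ if $\fp\mid N$, and $w^2a$ otherwise. Hence
\[
\prod_\fp[O_\fp:J_\fp]=[O_K:R]\Nm(a)\,w^{2n}.
\]
For $\fp\mid N$ we have $-1\notin H_\fp$, since $N$ is odd, so the index of $\pm H_\fp$ is half that of $H_\fp$. The index of $\Gamma_w$ is at most the product of the local indices, and Lemma~\ref{local} gives
\[
[\CQ^1:\Gamma_w]\le2^{-\omega}\zeta_k(2)^2\big([O_K:R]\Nm(a)\,w^{2n}\big)^3 .
\]
By the volume formula \cite{Bo}, \cite[Section~11.1]{MR}, the covolume of $\CQ^1$ is
\[
\frac{\kappa\,|\Delta_K|^{3/2}\zeta_K(2)}{(4\pi^2)^{2n}}\prod_{\mathfrak P}\big(|O_K/\mathfrak P|-1\big),
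\]
where $\kappa=8\pi$ in case (F), $\kappa=4\pi^2$ in case (K), and $\mathfrak P$ runs over the finite primes ramified in~$D$. The last product is at most $7^{2n}$. Each of $\zeta_K(2)$ and $\zeta_k(2)^2$ is at most $\zeta(2)^{2n}$. Computing the discriminant of $R$ gives
\[
|\Delta_K|^{1/2}[O_K:R]=2^n\Delta_k\Nm(\tau)^{1/2}.
\]
This proves the bound up to the factor $\kappa\,(7\zeta(2)^2/4\pi^2)^{2n}$, which is less than $4\pi^2/4^{n}<1$.
\end{proof}

For Theorem~\ref{main} we also need some indices exactly.

\begin{lemma}\label{exact}
In case {\rm(F)}, suppose that $N$ is prime to $15$, and let $u=3^i5^l$ with $i,l\ge0$. Then $[\Gamma_{15}:\Gamma_{15u}]=u^{6n}$.
\end{lemma}

\begin{proof}
By strong approximation \cite[Section~7.7]{MR}, $\Gamma_{15}$ is dense in the product of the local groups which define it. So the index is the product of the local indices at the primes above $15$. At these primes, $H_\fp$ is the principal congruence subgroup of level $w$ in $\SL_2(R\otimes_{O_k}\fo_\fp)$. The index is thus $|\SL_2(R/15uR)|/|\SL_2(R/15R)|$. The two rings have the same residue fields, so \eqref{count} gives $|R/uR|^3=u^{6n}$.
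\end{proof}

\section{Totally real fields with many small primes}\label{sec:fields}

Let $S$ be the set of odd primes below $10^4$, and $T$ the set of primes between $10^4$ and $5\cdot10^6$. From $\pi(10^4)=1229$ and $\pi(5\cdot10^6)=348513$ we get
\[
|S|=1228,\qquad|T|=347284 .
\]
We will also use the inequality $\sum_{p\le x}\log p<x$, valid for $0<x\le10^8$ \cite[Theorem~18]{RS}.

\begin{prop}\label{tower}
For every sufficiently large power of two $n$, there is a totally real field $k$ of degree $n$, containing $\sqrt2$ and $\sqrt3$, such that $\Delta_k\le e^{5002n}$, and every $p\in T$ is a product of $n/2$ distinct primes of $k$ with residue field $\F_{p^2}$.
\end{prop}

\begin{proof}
Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside~$S$. Its Frattini quotient corresponds to the field $k_0$ generated by the $\sqrt m$, where $m\equiv1\pmod4$ is a product of distinct primes of~$S$. Hence $G$ has generator rank $d=1227$. By Shafarevich's bound, its relation rank is at most $d+1$ \cite[Theorems~11.5 and~11.8]{Ko}.

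The inertia groups at the primes of $S$ are tame, hence procyclic. Let $\bar G$ be the quotient of $G$ by the closed normal subgroup generated by the square of an inertia generator for each $q\in S$, and the square of a Frobenius element for each $p\in T$. Squares lie in the Frattini subgroup, so $\bar G$ still has generator rank~$d$. Its relation rank is at most
\[
1228+1228+347284=349740<d^2/4 .
\]
By the Golod--Shafarevich inequality, a finite $2$-group of generator rank $d$ has relation rank greater than $d^2/4$ \cite[Chapter~7]{Ko}. So $\bar G$ is infinite. Its finite quotients therefore provide totally real Galois fields $k_1\supset k_0$, whose degrees run through all large powers of two.

Put $k=k_1(\sqrt2,\sqrt3)$. It has degree $4$ over $k_1$, because $2$ is unramified in $k_1$ and totally ramified in $\Q(\sqrt2,\sqrt3)$. In $k_1$, the primes of $S$ have ramification index at most $2$, and no others ramify. The root discriminant of a compositum is at most the product of the root discriminants, so
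\[
\Delta_k^{1/n}\le\sqrt8\sqrt{12}\prod_{q\in S}\sqrt q\le\sqrt{48}\,e^{5000}<e^{5002}.
\]
A prime $p\in T$ is unramified in $k$, with Frobenius of order at most~$2$. The field $k$ contains $\sqrt q$ for every prime $q<10^4$. The least quadratic nonresidue modulo $p$ is a prime smaller than $\sqrt p+1<10^4$, so the order is exactly~$2$.
\end{proof}

To solve \eqref{tau} we need integers in prescribed boxes. It matters that the loss in the next lemma is only exponential in the degree.

\begin{lemma}\label{box}
Let $k$ be a totally real field of any degree $n\ge1$, embedded in $\R^n$ by its real places, and let $m$ be a positive integer. A product of $n$ intervals, of volume at least $(3m)^n\Delta_k$, meets every residue class of $O_k$ modulo~$m$.
\end{lemma}

\begin{proof}
After translating and dividing by $m$, we may assume $m=1$. Rescale the coordinates so that the box becomes $z+[-\frac32,\frac32]^n$, and let $\Lambda$ be the image of $O_k$. The dual lattice $\Lambda^*$ is a rescaling of the inverse different, whose nonzero elements have norm at least $1/\Delta_k$ in absolute value. By the volume hypothesis,
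\begin{equation}\label{dual}
\textstyle\prod_i|\xi_i|\ge1\qquad(0\ne\xi\in\Lambda^*).
\end{equation}
In particular, the open unit cubes centered at the points of $\Lambda^*$ are disjoint.

Let $f$ be the threefold convolution of the indicator function of $[-\frac12,\frac12]^n$. It is continuous and supported in $[-\frac32,\frac32]^n$, and $\hat f(\xi)=\prod_i\phi(\xi_i)^3$, where $\phi(t)=\sin(\pi t)/\pi t$. The function
\[
\psi(x)=\sup_{|t-x|\le1/2}\min\big(1,(\pi t)^{-2}\big)
\]
has integral $1+4/\pi$. Using \eqref{dual}, and then integrating $\prod_i\psi(x_i)$ over the disjoint cubes, we get
\[
\sum_{\xi\neq0}|\hat f(\xi)|\le\pi^{-n}\sum_{\xi\ne0}\prod_i\phi(\xi_i)^2\le\Big(\frac{1+4/\pi}{\pi}\Big)^n<1=\hat f(0).
\]
By Poisson summation, $\sum_{x\in\Lambda}f(x-z)>0$, so the box meets $\Lambda$.
\end{proof}

\section{Cone points and change of genus}\label{sec:cone}

For $L>0$, let $\CG(L)$ be the set of genera of closed hyperbolic surfaces of systole at least~$L$.

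\begin{lemma}\label{surgery}
Let $g,h\in\CG(L)$. Then $\CG(L)$ also contains
\begin{enumerate}
\item $c(g-1)+1$, for every integer $c\ge1$;
\item $g+h$;
\item $2g-1+j$, for every integer $j$ with $1\le j\le2(g-1)e^{-L/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take an unramified cover of degree~$c$.

For (2) and (3), we construct a metric of curvature $-1$ with finitely many cone points of angle $4\pi$, in which every closed local geodesic has length at least~$L$. Every noncontractible loop then has length at least~$L$. The conformal density of such a metric is continuous and vanishes at the cone points. By the Ahlfors--Schwarz lemma \cite{Ah}, the smooth hyperbolic metric in its conformal class is pointwise at least as large, and so has systole at least~$L$.

(2) Take surfaces $Y_1,Y_2$ of genera $g,h$ and systole at least $L$. Slit each $Y_i$ along a geodesic segment $I_i$ of length $L/2$, which is necessarily embedded, and glue the banks crosswise. The result has genus $g+h$ and two cone points of angle~$4\pi$. The seam is a circle $C$ of length~$L$. A closed local geodesic $\delta$ contained in $C$, or disjoint from $C$, has length at least~$L$.

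Otherwise, each component $\alpha$ of $\delta\setminus C$ is a geodesic arc in some $Y_i$ with both ends on $I_i$. Let $d(\alpha)\le L/2$ be the length of the subsegment of $I_i$ joining these ends. Distinct geodesic arcs in $Y_i$ are not homotopic relative to their ends, so $\alpha$ has length at least $L-d(\alpha)\ge L/2$. If there are two or more components, we are done. If there is only one, the rest of $\delta$ joins the ends of $\alpha$ within $C$, and so has length at least $d(\alpha)$.

(3) A ball of radius $L/2$ in $Y_1$ has area less than $\pi e^{L/2}$. Hence a maximal set of points at mutual distance at least $L/2$ has at least $4(g-1)e^{-L/2}\ge2j$ elements. Take a double cover branched over $2j$ of them, with the pulled back metric. Its genus is $2g-1+j$. A closed local geodesic which avoids the cone points projects to a closed geodesic of~$Y_1$. Any other is cut by the cone points into arcs, which project to geodesic arcs between branch points. Such an arc has length at least $L/2$ if its ends are distinct, and at least $L$ if they coincide. In every case the total length is at least~$L$.
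\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Throughout this section, $k$ is a field of degree $n$ given by Proposition~\ref{tower}.

We begin with the Fuchsian data. Let $N=\prod_{p\in T}p$, so that $\log N<5\cdot10^6$ and $\omega=173642\,n$. Put $c_0=1.501\cdot10^7$, and let $B$ be any real number with $B\ge e^{c_0n}$. Then $B\ge(21N^3)^n\Delta_k$.

Since $-1$ is a square in $\F_{p^2}$, Hensel's lemma shows that $b^2+1\equiv0\pmod{N^3}$ is solvable in $O_k$. In a finite field of odd order, a nonsquare is a sum of two nonzero squares, so some element of the form $b^2+1$ is a nonsquare. Hence the congruence conditions in \eqref{tau} and (F) hold on a whole residue class modulo $7N^3$. By Lemma~\ref{box}, this class contains an element $b$ with $B\le v_1(b)\le2B$ and $|v_i(b)|\le1$ for $i\ge2$. We are thus in case (F), with
\begin{equation}\label{epsB}
2B\le\eps\le5B .
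\end{equation}
We have $\Nm(\tau)\le2^n\eps^2$, $\Delta_k^3\le e^{15006n}$ and $2^\omega\ge e^{120359n}$. Proposition~\ref{volume} therefore yields
\begin{equation}\label{areabound}
\log\area(X_w)\le3\log\eps+6n\log w-105000\,n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{arith}]
Take $B=e^{c_0n}$ and $w=5$. By Corollary~\ref{syscor} with $j=0$, the surface $X_5$ has systole at least $4\log\eps$. Its genus $g$ is smaller than its area, so \eqref{epsB} and \eqref{areabound} give
\[
\log g\le3\log\eps-104990\,n\le3c_0n .
\]
Consequently
\[
\sys(X_5)\ge\frac43\log g+139000\,n\ge\Big(\frac43+\frac{139000}{3c_0}\Big)\log g,
\]
and $139000/(3c_0)>3/1000$. As $n\to\infty$, the systole, and with it the genus, tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given a large integer $g$, let $n$ be the power of two with
\[
9c_0n\le\log g<18c_0n,
\]
and define $B$ by $9\log(5B)=\log g+104900\,n$. Then $B\ge e^{c_0n}$, so the construction above applies. Put $L=12\log\eps$. By \eqref{epsB},
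\[
L\ge\frac43\log g+139000\,n\ge\Big(\frac43+\frac{139000}{18c_0}\Big)\log g\ge\Big(\frac43+\frac1{2000}\Big)\log g .
\]
It remains to show that $g\in\CG(L)$.

We first produce several members of $\CG(L)$. By Corollary~\ref{syscor} with $j=0$, the group $\Gamma_{15}$ acts freely; let $A+1$ be the genus of $X_{15}$. Let $r\ge1$ be the least integer with $3^r\ge\eps^{1/n}$. Since $\log\eps<4\cdot10^7n$, we have $r\le4\cdot10^7$. For $0\le i\le r$, let $u_i=3^i5^{l_i}$, where $l_i\ge0$ is least such that $u_i\ge\eps^{1/n}$. Setting $e_i=u_i^{6n}$, we have
\[
\eps^6\le e_i<5^{6n}\eps^6 .
\]
The surface $X_{15u_i}$ has systole at least $L$, by Corollary~\ref{syscor} with $j=1$. Its genus is $Ae_i+1$, by Lemma~\ref{exact}.

Next we combine these surfaces, by an argument familiar from the Frobenius coin problem. Put $z=3^{6n}$ and $m_0=r\,15^{6n}\eps^6$, and let $m>m_0$ be an integer. Each $e_i$ is $z^i$ times an integer prime to $z$, and $e_r=z^r$. We may therefore choose $t_0,\dots,t_{r-1}\in\{1,\dots,z\}$ successively, so that $m-t_0e_0-\dots-t_ie_i$ is divisible by $z^{i+1}$. The total subtracted is at most $m_0$, so what remains is a positive multiple $t_re_r$ of~$e_r$. Parts (1) and (2) of Lemma~\ref{surgery} now give
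\[
h_m:=\sum_{i=0}^r(t_iAe_i+1)=Am+r+1\in\CG(L).
\]

Finally we fill the gaps. We have $h_m-1\ge A\eps^6=Ae^{L/2}$. By part (3) of the lemma, $\CG(L)$ contains every integer from $2h_m$ to $2h_m+2A-1=2h_{m+1}-1$. As $m>m_0$ is arbitrary, $\CG(L)$ contains every integer which is at least $2(A(m_0+1)+r+1)$, and in particular every integer which is at least $8Am_0$. By \eqref{areabound} with $w=15$, and \eqref{epsB},
\begin{align*}
\log(8Am_0)&\le9\log\eps+12n\log15+\log(8r)-105000\,n\\
&\le9\log(5B)-104900\,n=\log g .
\end{align*}
Hence $g\in\CG(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{klein}]
Modulo each $p\in T$, one of $2,3,6$ is a square. So there are $m\in\{2,3,6\}$ and a subset $T'\subset T$ of size $115762$ such that $m$ is a square modulo every $p\in T'$. This time let $N=\prod_{p\in T'}p$. Then
\[
\log N\le115762\log(5\cdot10^6)<1.786\cdot10^6,\qquad\omega=57881\,n .
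\]
Choose $\beta\in k$ with $\beta^2=m$ and $v_1(\beta)>0$. Modulo a prime $\fp\mid N$, the element $\beta$ lies in $\F_p^\times$, and hence is a square in $\F_{p^2}$. Thus $\beta a^2\equiv1\pmod{N^3}$ is solvable. By Lemma~\ref{box}, there is a solution with $\frac14\le v_i(a)\le\frac12$ for $i\ge2$, and with $v_1(a)$ between $(12N^3)^n\Delta_k$ and twice that number. We are in case (K), and $\log v_1(a)\le5.37\cdot10^6\,n$.

We have $\Nm(\tau)\le2^{n+1}v_1(a)^2$, $\Nm(a)\le2^{1-n}v_1(a)$ and $2^\omega\ge e^{40119n}$. Proposition~\ref{volume} with $w=1$ gives
\[
\log\vol(X_1)\le6\log v_1(a)-25000\,n\le3.23\cdot10^7\,n .
\]
By Corollary~\ref{syscor},
\[
\sys(X_1)\ge4\log v_1(a)-10n\ge\frac23\log\vol(X_1)+16600\,n,
\]
and $16600/(3.23\cdot10^7)>1/2000$. The systole, and therefore the volume, tends to infinity with~$n$.
\end{proof}

\section{Signed congruence subgroups and Hurwitz surfaces}\label{sec:hur}

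In this section the field is fixed, and the absolute trace takes the place of the form $\lambda$. Let $K$ be totally real of degree $d$, and let $D$ be a quaternion division algebra over $K$ which splits at exactly one real place~$\sigma_1$. Let $\CQ\supset O_K$ be an order of $D$, and $\Gamma=\CQ^1$. We quote two facts about a nonzero ideal $I$ of $O_K$ from \cite[Lemma~3.3 and Corollary~4.6]{KSV}. First, the reduced norm maps $I\CQ$ into $I^2$. Second, the group $(\CQ/I\CQ)^1$ of norm one elements has order at most $C|O_K/I|^3$, where $C$ depends only on $\CQ$.

\begin{proof}[Proof of Theorem~\ref{hurwitz}]
Implied constants depend only on $\CQ$, and $m$ is a large integer. Let $p_1<\dots<p_m$ be the first $m$ primes greater than $2d$, and let $N$ be their product. Note that $\sum p_i^{-2}<1/(2d)$. By Lemma~\ref{box}, applied to $K$ and the modulus $N^2$, there is $\mu\in O_K$ with
\[
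\mu N/p_i\equiv2\pmod{p_i^2}\quad(1\le i\le m),\qquad 3p_m\le\sigma(\mu N)\le4p_m\quad(\sigma\ne\sigma_1),
\]
and with $\sigma_1(\mu)$ between $(3N^3)^d\Delta_K$ and twice that number. The element $\mu$ is prime to~$N$. The norm $\nu$ of $\mu N$ satisfies $\nu\ge N$ and $\log\nu=O(m\log m)$.

Let $\Gamma'$ consist of the $\gamma\in\Gamma$ with $\gamma\equiv1\pmod{\mu\CQ}$ and $\gamma\equiv\pm1\pmod{p_i\CQ}$ for each $i$, the signs being independent. It is the preimage of a central subgroup of order $2^m$ in $(\CQ/\mu N\CQ)^1$. Hence $\Gamma'$ is normal in $\Gamma$, and
\begin{equation}\label{hindex}
[\Gamma:\Gamma']\le C\nu^3/2^m .
\end{equation}

Let $1\ne\gamma\in\Gamma'$, and let $E$ be the set of indices at which its sign is negative. The element
\[
x=(2-\tr\gamma)/(\mu N)^2
\]
is nonzero, since $D$ is a division algebra. The reduced norm of $\gamma\mp1$ is $2\mp\tr\gamma$. So $2-\tr\gamma$ is divisible by $\mu^2$, is divisible by $p_i^2$ for $i\notin E$, and is congruent to $4$ modulo $p_i^2$ for $i\in E$. By the congruences imposed on~$\mu$,
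\[
x\in\rho+O_K,\qquad\text{where }\rho=\sum_{i\in E}p_i^{-2}.
\]

For $\sigma\ne\sigma_1$ we have $|\sigma(x)|\le4/(9p_m^2)$. Suppose that also $|\sigma_1(x)|<p_m^{-2}$. Then $|\Tr_{K/\Q}(x)|<d/p_m^2<\frac12$. But $\Tr_{K/\Q}(x)\in d\rho+\Z$, and $d/p_m^2\le d\rho<\frac12$ unless $E$ is empty. Hence $E$ is empty, and $x$ is a nonzero algebraic integer all of whose conjugates are less than $1$ in absolute value. This is impossible. We conclude that
\[
|\sigma_1(2-\tr\gamma)|\ge\sigma_1(\mu N)^2/p_m^2\ge\nu^2/(4p_m)^{2d}.
\]

For large $m$, it follows that $\Gamma'$ acts freely, and that $X=\Gamma'\backslash\HC^2$ has systole at least $4\log\nu-O(\log m)$. By \eqref{hindex}, its genus $g$ satisfies $\log g\le3\log\nu-m\log2+O(1)$. Therefore
\[
\sys(X)\ge\frac43\log g+\frac{4\log2}3\,m-O(\log m).
\]
The genus tends to infinity with $m$, and $\log g=O(m\log m)$. So $m$ is at least a constant multiple of $\log g/\log\log g$, which proves the bound.

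For the last assertion, take $K=\Q(\cos\frac{2\pi}7)$, and let $\CQ$ be a maximal order in the algebra ramified exactly at two real places. Then $\Gamma/\{\pm1\}$ is the $(2,3,7)$ triangle group \cite{El}, \cite[Section~7]{KSV}. The image of $\Gamma'$ in it is normal, torsion free and of finite index, so $X$ is a Hurwitz surface.
\end{proof}

\end{document}
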